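# Harish-Chandra's integrability theorem for $GL_n$ and the classical groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a local field of characteristic $p>0$. We prove that the character of every irreducible smooth representation is a locally integrable function for $GL_n(F)$, its inner forms and the unitary groups for all $p$, and for symplectic and orthogonal groups for all odd $p$. We also obtain a local character expansion at inseparable elements. The main step uses a transformation resembling Neretin's linear-fractional action on infinite $p$-adic Grassmannians to construct a slice through such an element.

## 1. Introduction

### Previous results

Harish-Chandra [HC] proved that characters of reductive groups over local fields of characteristic zero are locally integrable. Over $F=\mathbb F_q((t))$, the best known results are as follows.

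- Jacquet and Langlands [JL] treated $GL_2$. Rodier [Ro], building on Howe [Ho], treated $GL_n$ near separable elements, and hence everywhere when $p>n$.
- Lemaire claimed the theorem for $GL_n$ in all characteristics [Le], and later for its inner forms. Aizenbud, Gourevitch, Kazhdan and Sayag [AGKS] found a flaw in these arguments. They record the non-cuspidal case as unresolved.
- Aizenbud, Avni, Gourevitch, Kazhdan and Sayag [A1], completing [AGKS], proved the theorem for *cuspidal* representations of $GL_n$ for all $p$. In [A2] they treat orbital integrals on unitary groups for odd $p$, and announce work in progress on characters.
- Cluckers, Gordon and Halupczok [CGH] treated reductive groups for sufficiently large $p$. Tsai [Ts] treated classical groups of rank $r$ for $p>6r+4$.

### Results

A *classical algebra* is a finite-dimensional semisimple $F$-algebra $A$ with an $F$-linear involution $*$, whose centre $Z$ contains an element $\eta$ with $\eta+\eta^*=1$. We allow $Z$ to be inseparable over $F$. Put
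$$G=\{g\in A:g^*g=1\},\qquad \mathfrak g=\{y\in A:y^*=-y\}.$$
Let $\Gamma\subset G$ be an open subgroup of finite index. Let $n$ be the largest degree of a simple factor of $A$.

For odd $p$ we may take $\eta=1/2$. For involutions of the second kind, $\eta$ exists for every $p$. For example, if $D$ is a division algebra, the exchange involution on $M_m(D)\times M_m(D)^{\rm op}$ gives $G=GL_m(D)$. So the groups $\Gamma$ include:

- $GL_n(F)$, $GL_m(D)$ and all unitary groups, for every $p$;
- symplectic, orthogonal and special orthogonal groups and their quaternionic forms, for every odd $p$.

**Theorem 1.** Let $\pi$ be a finitely generated admissible complex representation of $\Gamma$, for example an irreducible smooth one. Its character $\Theta_\pi$ is represented by a function in $L^\alpha_{\rm loc}(\Gamma)$ for every $1\le\alpha<1+2/n$.

For $GL_n$ with $n\ge2$ this range is sharp (§7). It agrees with the range in characteristic zero [GGH].

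Call $\gamma$ in $G$ or $\mathfrak g$ *reduced* if $E=Z[\gamma]$ is a product of fields. These fields may be inseparable over $Z$. By the double centralizer theorem, the centralizer $B$ of $\gamma$ in $A$ is then a classical algebra with centre $E$. Put $H=G\cap B$ and $\mathfrak h=\mathfrak g\cap B$. The closure of every $\Gamma$-orbit contains a reduced element (Lemma 3).

**Theorem 2.** Let $\gamma\in\Gamma$ be reduced. There is a continuous map $\Upsilon$ from a neighbourhood of $\gamma$ onto a ball in $\mathfrak h$, sending $\gamma$ to $0$ and Haar measure to a Haar measure, with the following property. For every $\pi$ as above there are constants $c_{\mathcal O}$ such that
$$\Theta_\pi=\sum_{\mathcal O}c_{\mathcal O}\,\widehat\mu_{\mathcal O}\circ\Upsilon$$
almost everywhere near $\gamma$. Here $\mathcal O$ runs over the nilpotent $(\Gamma\cap H)$-orbits in $\mathfrak h$, and $\widehat\mu_{\mathcal O}$ is the Fourier transform of the invariant measure on $\mathcal O$.

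Special linear and special unitary groups of degree prime to $p$ follow (§7). We make no claim about those of degree divisible by $p$, or about other reductive groups.

### Method

At an inseparable element, such as $\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$ for $p=2$, the centralizer is not transversal to the orbit. Harish-Chandra's descent therefore fails.

We replace it by a construction formally resembling the one behind Neretin's $p$-adic Hua measures [Ne]. He regards a matrix as a corner of a chart in an infinite Grassmannian. A group containing infinite triangular matrices acts on the chart by $w\mapsto(a+wc)^{-1}(b+wd)$. Its effect on measures is checked level by level in a projective system, and the other classical series arise by imposing an involution.

We use the infinite triangular matrix of Hasse derivatives in $t$. Conjugating $\gamma$ by a factor of the form $a+wc$ produces a transversal slice on which the centralizer acts linearly, up to conjugacy (§4). The slice is only Lipschitz, so we check invariance of measure on finite quotients instead of computing Jacobians.

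Section 5 adapts the finiteness argument of Howe and Harish-Chandra. Section 6 uses homogeneity, as in [HC] and [Ts]. It adds a covering argument, because in characteristic $p$ the centre can be tangent to a nilpotent orbit.

## 2. Preliminaries

Dimensions are over $F$ unless stated otherwise. Norms on $F$-spaces are defined by lattices, and balls are centred at $0$ unless a centre is named. Fix a character $\psi$ of $F$ that is trivial on $\mathbb F_q[[t]]$ but not on $t^{-1}\mathbb F_q[[t]]$. The letter $X$ denotes either $G$ or $\mathfrak g$. We write $\mathfrak g_x$ for the centralizer of $x\in X$ in $\mathfrak g$.

The Cayley map
$$\operatorname{cay}(y)=(1+\eta y)(1-\eta^*y)^{-1}=1+y+O(|y|^2)$$
is a conjugation-equivariant analytic chart of $G$ near $1$. It satisfies
$$\operatorname{cay}(y)\operatorname{cay}(v)=\operatorname{cay}\bigl(y+v+O(|y||v|)\bigr).\tag{1}$$
It takes small balls to compact open subgroups, and Haar measure on them to Haar measure.

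Choose a $*$-invariant linear form $\ell:A\to F$ that factors through the reduced trace and makes $\ell(ab)$ nondegenerate. Put $\beta(x,y)=\ell(\eta xy)$ on $\mathfrak g$. This invariant symmetric form is nondegenerate, because $\beta(x,a-a^*)=\ell(xa)$. We use it, together with left translation on $G$, to identify all cotangent spaces of $X$ with $\mathfrak g$.

Let $\mathcal N$ be the nilpotent cone of $\mathfrak g$, and let $\mathfrak z=Z\cap\mathfrak g$. Nilpotent elements have reduced trace zero, so $\beta(\mathcal N,\mathfrak z)=0$.

Each $*$-simple factor of $A$ gives a form of $GL$, $Sp$ or $O$ over the local field $K$ of symmetric central elements. The characteristic is good, and the Lie algebra has a nondegenerate invariant form. The following facts therefore hold, factor by factor, by McNinch [Mc].

- **(N1)** $\mathcal N$ is a finite union of $\Gamma$-orbits. Each is a locally closed submanifold, with tangent space $[\mathfrak g,e]$ at $e$.
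- **(N2)** For $e\in\mathcal N$ there is a product $\lambda:F^\times\to G$ of rational cocharacters of the factors whose weight spaces satisfy $e\in\mathfrak g(2)$ and $\mathfrak g_e\subset\mathfrak g(\ge0)$. By duality, $\mathfrak g(\ge1)\subset[\mathfrak g,e]$.
- **(N3)** The invariant measure $\mu_{\mathcal O}$ on a nilpotent orbit $\mathcal O$ is a Radon measure on $\mathfrak g$.

By (N1) and (N3), the $\mu_{\mathcal O}$ span the $\Gamma$-invariant distributions supported on $\mathcal N$.

Put $s=t^{[G:\Gamma]!}$, so that $\lambda(s)\in\Gamma$ for every $\lambda$. By (N2), an element is nilpotent exactly when $0$ lies in the closure of its $\Gamma$-orbit. Also $s^2\mathcal O=\mathcal O$. The measure $\mu_{\mathcal O}$ comes from the symplectic form $\beta(x,[\cdot,\cdot])$ at $x\in\mathcal O$. Hence
$$\widehat\mu_{\mathcal O}(s^2y)=|s|^{-\dim\mathcal O}\,\widehat\mu_{\mathcal O}(y),\qquad \widehat\mu_{\mathcal O}(y+c)=\widehat\mu_{\mathcal O}(y)\quad(c\in\mathfrak z).\tag{2}$$

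For every $e\in\mathcal N$ and every nilpotent orbit $\mathcal O$,
$$\dim\mathfrak g+\dim\mathfrak g_e-2\dim\mathfrak z\ \ge\ (1+2/n)\dim\mathcal O.\tag{3}$$
It suffices to check this on one factor, with dimensions over $K$. If the factor has rank $r$ and $\nu$ roots, then $\dim\mathfrak g=\nu+r$, $\dim\mathfrak g_e\ge r$ and $\dim\mathcal O\le\nu$. In each classical type $\nu\le n(r-\dim\mathfrak z)$, which gives (3).

**Lemma 3.** The closure of the $\Gamma$-orbit of any $x\in X$ contains a reduced element.

*Proof.* The commutative algebra $Z[x]$ is $*$-stable. Suppose its nilradical is nonzero. The last nonzero power of the nilradical contains some $v\ne0$ with $v^*=\pm v$, and $v^2=0$.

Choose an idempotent $f_0$ with $f_0A=vA$. Then $f_0^*f_0=0$. The element $f=f_0-\eta f_0f_0^*$ is an idempotent with $fA=vA$ and $f^*f=ff^*=0$. So
$$\lambda(b)=bf+(1-f-f^*)+b^{-1}f^*\qquad(b\in F^\times)$$
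lies in $G$.

The algebra $Z[x]$ preserves $fA$ and is $*$-stable, so it lies in the sum of the nonnegative weight spaces of $\lambda$. Thus $a\mapsto\lim_{j\to\infty}\operatorname{Ad}(\lambda(s^j))a$ is a $Z$-algebra homomorphism on $Z[x]$. It kills $v=fvf^*$. The image $x_0$ of $x$ lies in the orbit closure, and $\dim Z[x_0]<\dim Z[x]$. Now use induction. ∎

## 3. Wave fronts and Lipschitz slices

A *generalized function* is a linear functional on smooth compactly supported measures. We write it under an integral sign.

Let $V$ be a finite-dimensional $F$-space and $\mathcal C\subset V^*$ a closed cone. For $\varepsilon\in\{q^{-1},q^{-2},\dots\}$ put
$$\mathcal C_\varepsilon=\{\xi:\operatorname{dist}(\xi,\mathcal C)\le\varepsilon|\xi|\}.$$
Membership of $\xi$ in $\mathcal C_\varepsilon$ is unchanged by adding a vector of norm at most $\varepsilon|\xi|$.

Following Heifetz [He], we write $\mathrm{WF}_v\,\theta\subset\mathcal C$ if for every $\varepsilon$ there is a ball $L$ such that
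$$\int_L\theta(v+y)\,\psi(\xi(y))\,dy=0\quad\text{for all sufficiently large }\xi\notin\mathcal C_\varepsilon.\tag{4}$$
Then (4) also holds for every smaller lattice, whose indicator function is a finite combination of characters of $L$. So the condition does not depend on the norm.

A map $\Psi$ has *strict derivative* $D$ at $0$ if $D$ is $F$-linear and the Lipschitz constant of $\Psi-D$ on the ball of radius $r$ tends to $0$ with $r$.

**Lemma 4.** Suppose $\Psi$ has a surjective strict derivative $D$ at $0$. On every sufficiently small ball $L$,
$$\Psi=\Psi(0)+D\circ\tau,$$
where $\tau$ is a measure-preserving isometry of $L$ onto itself. In particular, the pullback $\Psi^*\Theta$ of a generalized function $\Theta$ is defined on $L$. It is $L^\alpha$ near $y$ if and only if $\Theta$ is $L^\alpha$ near $\Psi(y)$. If $\mathrm{WF}_{\Psi(0)}\Theta\subset\mathcal C$, then $\mathrm{WF}_0\Psi^*\Theta\subset D^t\mathcal C$.

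*Proof.* Choose a linear right inverse $j$ of $D$, and put $\tau(y)=y+j(\Psi(y)-\Psi(0)-Dy)$. On a small ball $L$, the map $\tau-\mathrm{id}$ has Lipschitz constant less than $1$. So $\tau$ is an isometry fixing $0$, and it permutes each finite set $L/t^kL$. It is therefore a bijection of $L=\varprojlim L/t^kL$ that preserves the limit of the uniform measures.

The remaining assertions are immediate for a linear surjection. It remains to show that $\tau$ preserves the wave front condition. Take $L$ so small that (4) holds at $v=0$ and $\tau^{-1}-\mathrm{id}$ is $\varepsilon$-Lipschitz. Then
$$\int_L\theta(\tau y)\,\psi(\xi(y))\,dy=\int_L\theta(y)\,\psi(\xi(y))\,\psi(\xi(\tau^{-1}y-y))\,dy.$$
For large $\xi$, the last factor is invariant under translations of norm at most $1/(\varepsilon|\xi|)$. It is thus a finite combination of characters $\psi(\xi'(y))$ with $|\xi'|\le\varepsilon|\xi|$. So the integral vanishes for large $\xi\notin\mathcal C_\varepsilon$. ∎

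In particular the wave front condition is independent of charts. Call a generalized function on $X$ *admissible* if it is $\Gamma$-invariant and its wave front at every point lies in $\mathcal N$.

**Lemma 5.** Each $\widehat\mu_{\mathcal O}$ is admissible. So is $\Theta_\pi$, extended by zero to $G$.

*Proof.* For $\widehat\mu_{\mathcal O}$, the integral in (4) vanishes unless $\xi$ is within a bounded distance of $\mathcal N$.

For $\Theta_\pi$ we use Howe's intertwining argument. Let $L_r\subset\mathfrak g$ be the ball of radius $r$, and put $K_r=\operatorname{cay}(L_r)$. Choose $r_0$ so that $\pi$ is generated by its $K_{r_0}$-fixed vectors. Fix $\gamma\in\Gamma$ and $\varepsilon$, and take $r$ small compared with $\varepsilon$. For a large covector $\xi$, define $f$ on $\gamma K_r$ by $f(\gamma\operatorname{cay}y)=\psi(\xi(y))$, and extend it by zero.

Put $r'=1/(\varepsilon|\xi|)$. By (1), $f(gk)=f(g)\chi(k)$ for $k\in K_{r'}$, where $\chi(\operatorname{cay}v)=\psi(\xi(v))$ is a character of $K_{r'}$. If $\Theta_\pi(f)\ne0$, the operator $\int_{K_{r'}}\chi(k)\pi(k)\,dk$ is therefore nonzero. It is then nonzero on a vector fixed by some $gK_{r_0}g^{-1}$. So $\chi$ is trivial on $K_{r'}\cap gK_{r_0}g^{-1}$, and
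$$\xi\in\bigl(L_{r'}\cap\operatorname{Ad}(g)L_{r_0}\bigr)^\perp=L_{r'}^\perp+\operatorname{Ad}(g)L_{r_0}^\perp.$$

Thus $\xi=\xi_1+\xi_2$, where $|\xi_1|\le\varepsilon|\xi|$ and the characteristic polynomial of $\xi_2$ lies in a fixed bounded set. If such elements $\xi_2$ tend to infinity, their rescalings to the unit sphere accumulate only on $\mathcal N$. Hence $\xi\in\mathcal N_\varepsilon$ once $\xi$ is large. ∎

A *slice* at $x\in X$ is a map $z$ from a ball $L$ in an $F$-space $S$ to $X$, with $z(0)=x$, whose strict derivative $D$ at $0$ exists and induces an isomorphism $S\to T_xX/[\mathfrak g,x]$. Put $\Psi(g,y)=gz(y)g^{-1}$ on $\Gamma\times L$.

Apply Lemma 4 near $(1,0)$ and translate by $\Gamma$. After shrinking $L$, pullback by $\Psi$ is defined. If $\Theta$ is $\Gamma$-invariant, then
$$\Psi^*\Theta=1\otimes\theta$$
for a unique generalized function $\theta$ on $L$. We call $\theta$ the *restriction* of $\Theta$ to the slice.

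**Lemma 6.**

(a) $\Theta$ is $L^\alpha$ near $z(y)$ if and only if $\theta$ is $L^\alpha$ near $y$.

(b) Let $\tau$ be a measure-preserving homeomorphism between open subsets of $L$. Suppose that
$$z(\tau y)=g(y)z(y)g(y)^{-1}+c,$$
with $g(y)\in\Gamma$ continuous in $y$. Here either $c=0$, or $X=\mathfrak g$, $c\in\mathfrak z$ and $\Theta$ is invariant under translation by $c$. Then $\theta\circ\tau=\theta$.

(c) If $\Theta$ is admissible, then $\mathrm{WF}_0\theta\subset D^t(\mathcal N\cap\mathfrak g_x)$.

*Proof.* Part (a) follows from Lemma 4.

For (b), the homeomorphism $(g,y)\mapsto(g\,g(y)^{-1},\tau y)$ preserves the product Haar measure, since $\Gamma$ is unimodular. Composing $\Psi$ with it gives $\Psi+c$. So it preserves $1\otimes\theta$, which gives (b).

For (c), Lemma 4 gives $\mathrm{WF}_0(1\otimes\theta)\subset\mathcal C:=(d\Psi)^t\mathcal N$. The annihilator of $[\mathfrak g,x]$ is $\mathfrak g_x$. Hence $\mathcal C\cap(0\times S^*)=0\times\mathcal C'$, where $\mathcal C'=D^t(\mathcal N\cap\mathfrak g_x)$. The unit vectors $(0,\xi)$ with $\xi\notin\mathcal C'_\varepsilon$ form a compact set disjoint from $\mathcal C$. This set is disjoint from some $\mathcal C_{\varepsilon'}$. Now apply (4) to $1\otimes\theta$ with $\varepsilon'$. ∎

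## 4. Descent at inseparable elements

### 4.1. Taylor expansion

**Lemma 7.** There are additive maps $\partial_j:A\to A$ for $j\ge0$, commuting with $*$ and with $\partial_0=\mathrm{id}$, such that
$$\partial_k(ab)=\sum_{i+j=k}\partial_i(a)\partial_j(b),\qquad|\partial_ja|\le C^j|a|$$
for some constant $C$. The derivation $\partial=\partial_1$ is nonzero on each field factor of $Z$.

For $GL_n(F)$, these are the entrywise Hasse derivatives in $t$.

*Proof.* We may assume that $A$ is $*$-simple, with field of symmetric central elements $K=k((u))$. The ring $K\{T\}$ of power series with positive radius of convergence is a henselian local ring. The map $\mathcal T_0:a(u)\mapsto a(u+T)$ is a homomorphism $K\to K\{T\}$. The $j$-th coefficient of $\mathcal T_0(a)$ has absolute value at most $|u|^{-j}|a|$.

Extend scalars of $(A,*)$ to $K\{T\}$ in two ways: through $\mathcal T_0$, and through the inclusion of constants. The two algebras with involution agree modulo $T$. Étale-locally, both are isomorphic to the same split algebra with involution, defined over $\mathbb F_p$.

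The automorphism group scheme of that split algebra is smooth. It is $PGL\rtimes\mathbb Z/2$ for an involution of the second kind, and otherwise $PGSp$ or $PGO$ with $p$ odd [KMRT, §23]. So the scheme of isomorphisms between the two algebras is smooth. By Hensel's lemma, the identity modulo $T$ lifts to an isomorphism.

This gives a $*$-homomorphism $\mathcal T:A\to A\otimes_KK\{T\}$ that extends $\mathcal T_0$ and reduces to the identity. Write $\mathcal T(a)=\sum\partial_j(a)T^j$. The bound follows by expanding $a$ in a $K$-basis of $A$. Finally, $\partial u=1$. ∎

### 4.2. A linear-fractional transformation

Let $\mathcal E$ be the Banach ring of additive Lipschitz maps $A\to A$. Embed $A$ in $\mathcal E$ by left multiplication. Its image is exactly the commutant of the right multiplications.

Consider series $\sum a_jT^j$ over $A$ with $|a_j|=O(C^j)$, written as columns. For small $\delta\in A$, put $w_\delta=(\delta,\delta^2,\dots)$. The kernel of the row $(1,w_\delta)$ is a point in the standard chart of the Grassmannian of subgroups of this space of series. Its coordinate is $w_\delta$, with corner $\delta$.

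Taylor expansion of the coefficients is the infinite triangular matrix
$$(\partial_{i-j})_{i\ge j\ge0}=\begin{pmatrix}1&0\\ \mathbf c&\mathbf d\end{pmatrix}.$$
It acts on the chart by $w\mapsto(1+w\mathbf c)^{-1}w\mathbf d$. At $w_\delta$, the automorphy factor is
$$u_\delta=1+w_\delta\mathbf c=\sum_{j\ge0}\delta^j\partial_j\in\mathcal E^\times,$$
and the new corner is $u_\delta^{-1}\delta u_\delta$. We will show that conjugation by this factor carries the whole centralizer of $\delta$ into $A$, although $u_\delta$ need not be $F$-linear.

For $a\in A$ define $R_\delta(a)\in\mathcal E$ by
$$R_\delta(a)v=\sum_j\delta^j\,v\,\partial_j(a).$$
Thus $R_0(a)$ is right multiplication by $a$. The product rule gives
$$u_\delta R_0(a)=R_\delta(a)u_\delta.\tag{5}$$

We next make $u_\delta$ unitary. The symmetric pairing $\psi(\ell(v^*v'))$ identifies $A$ with its Pontryagin dual. Taking adjoints defines an involution $\dagger$ on $\mathcal E$. It is bounded, because the annihilator of a ball of radius $r$ is comparable to a ball of radius $1/r$. The adjoint of $v\mapsto avb$ is $v\mapsto a^*vb^*$. In particular, $\dagger$ extends $*$.

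Assume from now on that $\delta^*=\delta$. Then $R_\delta(a)^\dagger=R_\delta(a^*)$. By (5) and its adjoint, $m_\delta=u_\delta^\dagger u_\delta$ commutes with every $R_0(a)$. So $m_\delta$ is a symmetric element of $A$ near $1$.

For symmetric $m$ near $1$, solve $k^*mk=1$ in the form $k=1+\eta x$ with $x$ symmetric. The implicit function theorem gives an analytic solution
$$k(m)=1-\eta(m-1)+O(|m-1|^2).$$
Put $U_\delta=u_\delta k(m_\delta)$. This operator is unitary and also satisfies (5). Expanding gives
$$U_\delta=1+\eta^*\delta\,\partial-\eta\,\partial^\dagger\delta+\operatorname{err}(\delta),\tag{6}$$
where products are taken in $\mathcal E$. The error vanishes at $0$ and has Lipschitz constant $O(r)$ on $|\delta|\le r$.

Let $b\in A$, and let $\delta,\delta'$ be small and symmetric. If $b\delta=\delta'b$, then $bR_\delta(a)=R_{\delta'}(a)b$. By (5), $U_{\delta'}^{-1}bU_\delta$ then commutes with all right multiplications. Thus
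$$b\delta=\delta'b\quad\Longrightarrow\quad U_{\delta'}^{-1}\,b\,U_\delta\in A.\tag{7}$$

### 4.3. The slice

**Proposition 8.** Let $\gamma\in X$ be reduced. There is a slice $z$ at $\gamma$, defined on a ball in $\mathfrak h$, such that the restriction $\theta$ of any admissible $\Theta$ satisfies:

(i) for every compact subset of $\Gamma\cap H$, there is a neighbourhood of $0$ on which $\theta\circ\operatorname{Ad}(h)=\theta$ for all $h$ in that subset;

(ii) $\mathrm{WF}_0\theta$ lies in the nilpotent cone of $\mathfrak h$.

*Proof.* **Construction.** Let $\sigma\in E$ be the sum of the identities of those field factors of $E$ that are separable over the corresponding factor of $Z$. Then $\sigma^*=\sigma$. For small $y\in\mathfrak h$, define $\gamma_y$, $\kappa$ and $\omega$ as follows.

| | $\gamma_y$ | $\kappa$ | $\omega$ |
|---|---|---|---|
| $X=\mathfrak g$ | $\gamma+\sigma y$ | $\sigma$ | $(1-\sigma)\gamma$ |
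| $X=G$ | $\gamma\operatorname{cay}(\sigma y)$ | $\sigma\gamma$ | $(1-\sigma)(\gamma-\gamma^{-1})$ |

In both cases $\omega^*=-\omega$. In an inseparable factor of $E$ we have $\gamma\ne0,\pm1$, so $\omega$ is nonzero there.

The element $\delta=\omega y$ is symmetric and commutes with $\gamma_y\in X$. By (7) and unitarity,
$$z(y):=U_\delta^{-1}\gamma_yU_\delta\in X.$$
For $h\in H$, put $g(h,y)=U_{h\delta h^{-1}}^{-1}\,h\,U_\delta$. This element lies in $G$ for the same reasons. It is continuous in $(h,y)$, equals $h$ at $y=0$, and satisfies
$$z(hyh^{-1})=g(h,y)\,z(y)\,g(h,y)^{-1}.\tag{8}$$

**Derivative.** Write $\gamma'=\partial(\gamma)\in A$. In $\mathcal E$ we have $[\gamma,\partial]=-\gamma'$ and $[\gamma,\partial^\dagger]=[\partial,\gamma^*]^\dagger=\gamma'$. By (6), $z$ has the $F$-linear strict derivative
$$D(y)=\kappa y-\eta^*\omega y\gamma'-\eta\gamma'\omega y.$$

**Transversality.** Let $P=\sum p_ix^i$ be the polynomial over $Z$ whose component on each field factor is the minimal polynomial of $\gamma$. These components are squarefree. Define
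$$dP(a)=\sum_ip_i\sum_{j+l=i-1}\gamma^ja\gamma^l.$$
This map plays the role of the Bushnell–Kutzko corestriction used in [Le]. It is a $B$-bimodule map $A\to A$, and $dP([\gamma,a])=[P(\gamma),a]=0$. Moreover,
$$dP(1)=P'(\gamma),\qquad dP(\gamma')=-P^\partial(\gamma),$$
where $P^\partial=\sum\partial(p_i)x^i$. The second identity follows by applying $\partial$ to $P(\gamma)=0$. Since a derivation preserves the centre, we obtain
$$dP(D(y))=v\,y,\qquad v=\kappa P'(\gamma)+\omega P^\partial(\gamma)\in E.\tag{9}$$

We claim that $v$ is a unit. Consider a field factor of $E$, given by a monic irreducible factor $Q$ of $P$ over a field factor $K$ of $Z$. Write $P=QQ_1$. In this factor of $E$ we have $Q_1(\gamma)\ne0$ and
$$v=\bigl(\kappa Q'(\gamma)+\omega Q^\partial(\gamma)\bigr)Q_1(\gamma).$$

If $Q$ is separable, then $\omega=0$ and $\kappa Q'(\gamma)\ne0$.

If $Q$ is inseparable, then $\kappa=0$, $\omega\ne0$ and $Q\in K[x^p]$. Since $[K:K^p]=p$, the kernel of $\partial$ on $K$ is $K^p$. If $Q^\partial$ were zero, $Q$ would be a $p$-th power. So $Q^\partial\ne0$. Its degree is less than $\deg Q$, and hence $Q^\partial(\gamma)\ne0$. This proves the claim.

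By (9), the composite
$$\mathfrak h\xrightarrow{\ D\ }T_\gamma X/[\mathfrak g,\gamma]\xrightarrow{\ dP\ }A$$
is injective and $H$-equivariant. The first two spaces have the same dimension. So the first arrow is bijective and the second is injective. The second arrow is $H$-equivariant, and therefore the first is too. In particular, $z$ is a slice.

**Conclusion.** The map $\operatorname{Ad}(h)$ preserves a nondegenerate form on $\mathfrak h$, so it preserves Haar measure. For $h$ in a compact subset of $\Gamma\cap H$ and $y$ small, we have $g(h,y)\in\Gamma$. Thus (i) follows from (8) and Lemma 6(b).

The linear map $D^t:\mathfrak g_\gamma=\mathfrak h\to\mathfrak h^*\cong\mathfrak h$ is $H$-equivariant. It therefore preserves the set of elements whose orbit closure contains $0$, which is the nilpotent cone. So (ii) follows from Lemma 6(c). ∎

## 5. Invariant germs

We state the next result for $(\Gamma,\mathfrak g)$. It will be applied to $(\Gamma\cap H,\mathfrak h)$.

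**Proposition 9.** Let $\theta$ be a generalized function near $0\in\mathfrak g$ satisfying (i) and (ii) for $(\Gamma,\mathfrak g)$. Then, near $0$, it is a linear combination of the $\widehat\mu_{\mathcal O}$.

*Proof.* **Step 1: contracting nearly nilpotent elements.** Let $\Lambda\subset\mathfrak g$ be the Lie algebra of a special parahoric subgroup, chosen factor by factor. It is stable under that subgroup and graded by a maximal split torus. By the Iwasawa decomposition [Ti], every rational cocharacter defines the same filtration $\mathfrak g(\ge i)$ as one for which $\Lambda$ is graded.

Use $\Lambda$ to define the norm, and put $L=\Lambda^\perp$. Fix a compact open subgroup $K_1\subset\Gamma$ preserving $\Lambda$.

Let $Y\in\mathcal N$ with $|Y|=1$. Replace the cocharacter in (N2) by one that grades $\Lambda$ and has the same filtration. Its value $a\in\Gamma$ at $s$ satisfies
$$|\operatorname{Ad}(a)Y|<1,\qquad\Lambda_a:=\Lambda+\operatorname{Ad}(a)^{-1}\Lambda\subset\Lambda+[\mathfrak g,Y].$$
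Represent the finitely many elements of $\Lambda_a/\Lambda$ by brackets $[m,Y]$. If $b\in F$ is large and $x/b$ is close to $Y$, then
$$\operatorname{Ad}(\operatorname{cay}(m/b))x=x+[m,x/b]+O(|b|^{-1})\equiv x+[m,Y]\pmod\Lambda.$$

The unit sphere of $\mathcal N$ is compact. So there are a finite set $\mathcal A\subset\Gamma$ and an $\varepsilon$ such that every sufficiently large $x\in\mathcal N_\varepsilon$ has some $a\in\mathcal A$ with
$$|\operatorname{Ad}(a)x|<|x|,\qquad x+\Lambda_a\subset\operatorname{Ad}(K_1)x+\Lambda.\tag{10}$$

**Step 2: a finite-dimensional space.** For a generalized function $\phi$ on $L$, let
$$c_\phi(x)=\int_L\phi(y)\,\psi(\beta(x,y))\,dy\qquad(x\in\mathfrak g/\Lambda).$$
For $R\ge1/\varepsilon$, let $J_R$ be the space of those $\phi$ such that:

- $\phi$ is $K_1$-invariant;
- $\phi\circ\operatorname{Ad}(a)=\phi$ on $L\cap\operatorname{Ad}(a)^{-1}L$ for each $a\in\mathcal A$;
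- $c_\phi(x)=0$ whenever $|x|>R$ and $x\notin\mathcal N_\varepsilon$.

Let $\phi\in J_R$, and let $x$ and $a$ be as in (10). Then $c_\phi$ is constant on $x+\Lambda_a$. Averaging over this coset, and then applying $a$, gives
$$c_\phi(x)=\int_{L\cap\operatorname{Ad}(a)^{-1}L}\phi(y)\,\psi(\beta(x,y))\,dy=\int_{L\cap\operatorname{Ad}(a)L}\phi(y)\,\psi(\beta(\operatorname{Ad}(a)x,y))\,dy.$$
The last integral is the average of $c_\phi(\operatorname{Ad}(a)x+v)$ over $v\in\Lambda+\operatorname{Ad}(a)\Lambda$. For large $x$, all these arguments have norm less than $|x|$. By induction on the norm, $\phi$ is determined by the values of $c_\phi$ on a fixed finite set. So $\dim J_R<\infty$.

**Step 3: dilation.** Put $(M\phi)(y)=\phi(ty)$. Then
$$c_{M\phi}(x)=\sum_{v\in\Lambda/t\Lambda}c_\phi\bigl(t^{-1}(x+v)\bigr),$$
so $MJ_R\subset J_R$. By (i) and (ii), we have $M^m\theta|_L\in J_R$ for some $m$ and $R$. The operator $M$ is invertible on germs at $0$. Hence $Q(M)\theta=0$ on some ball $L'$, for a polynomial $Q$ with $Q(0)=1$.

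Put $M_1=1-Q(M)$, a polynomial in $M$ without constant term. The generalized function $M_1^j\theta$ is defined on $t^{-j}L'$, and these functions are compatible as $j$ grows. They extend the germ of $\theta$ to a solution $\tilde\theta$ of $Q(M)\tilde\theta=0$ on all of $\mathfrak g$.

Any global solution $\phi$ satisfies $\phi=M_1^j\phi$ for all $j$. So it vanishes if it vanishes near $0$. Applying this to $\tilde\theta\circ\operatorname{Ad}(h)-\tilde\theta$ shows that $\tilde\theta$ is $\Gamma$-invariant.

Finally, let $f\in C_c^\infty(\mathfrak g\setminus\mathcal N)$. Its support misses some $\mathcal N_{\varepsilon'}$. Choose a small ball $L''$ on which $\theta$ satisfies (4) for $\varepsilon'$. For large $j$ we have $t^j\operatorname{supp}\hat f\subset L''$, and
$$\int(M^j\tilde\theta)\,\hat f=q^{j\dim\mathfrak g}\int f(x)\int_{L''}\theta(y)\,\psi(\beta(t^{-j}x,y))\,dy\,dx=0.$$
Since $\tilde\theta=M_1^j\tilde\theta$, it follows that $\int\tilde\theta\hat f=0$. So $\tilde\theta$ is the Fourier transform of an invariant distribution supported on $\mathcal N$. ∎

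## 6. Integrability of the nilpotent Fourier transforms

**Proposition 10.** If $1<\alpha<1+2/n$, then $\widehat\mu_{\mathcal O}\in L^\alpha_{\rm loc}(\mathfrak g)$ for every nilpotent orbit $\mathcal O$.

*Proof.* We use induction on $\dim A$. We may assume $\dim\mathcal O>0$, since otherwise $\mathcal O=\{0\}$ and $\widehat\mu_{\mathcal O}$ is constant.

Let $\Sigma$ be the closed set of points near which $\widehat\mu_{\mathcal O}$ is not $L^\alpha$. By (2), it is stable under $\Gamma$, under translation by $\mathfrak z$, and under multiplication by $s^{\pm2}$.

**Step 1: reduction to $\mathfrak z+\mathcal N$.** Let $x\in\Sigma$. By Lemma 3, its orbit closure contains a reduced $\gamma\in\Sigma$. If $\gamma\notin\mathfrak z$, its centralizer $B$ has smaller dimension than $A$, and the simple factors of $B$ have degree at most $n$. Propositions 8 and 9, the induction hypothesis and Lemma 6(a) then give $\gamma\notin\Sigma$, a contradiction.

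So $\gamma\in\mathfrak z$, and $x-\gamma$ is nilpotent. Thus $\Sigma=\mathfrak z+\Sigma_0$, where $\Sigma_0=\Sigma\cap\mathcal N$.

The central summand of an element of $\mathfrak z+\mathcal N$ is unique. It has the same eigenvalues as the element, so it is bounded on bounded sets. Since $\mathcal N$ is closed, it depends continuously on the element.

Suppose that $\Sigma_0$ is nonempty. By (N1), we may choose $e\in\Sigma_0$ whose orbit is open in $\Sigma_0$.

**Step 2: a contracting slice.** Take $\lambda$ as in (N2). Choose a graded complement $S\subset\mathfrak g(\le0)$ to $[\mathfrak g,e]$, with a graded norm. Let $\theta$ be the restriction of $\widehat\mu_{\mathcal O}$ to the slice $y\mapsto e+y$, on a small ball $L\subset S$.

The map $\rho=s^2\operatorname{Ad}(\lambda(s))^{-1}$ fixes $e$ and acts on $S(i)$ by $s^{2-i}$. For $i\le0$ we have $\dim S(i)=\dim\mathfrak g(i)-\dim\mathfrak g(i-2)$. Using $\dim\mathfrak g(i)=\dim\mathfrak g(-i)$, we get
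$$\sum_i(2-i)\dim S(i)=\dim\mathfrak g+\dim\mathfrak g_e=:d.$$
Together with (2), this gives
$$|\det\nolimits_S\rho|=|s|^d,\qquad\theta\circ\rho=|s|^{-\dim\mathcal O}\,\theta.\tag{11}$$

Put $\Sigma'=\{y\in S:e+y\in\Sigma\}$. For $y\in\Sigma'$, let $\zeta(y)\in\mathfrak z$ be the central summand of $e+y$. Then $\rho\Sigma'=\Sigma'$ and $\zeta(\rho y)=s^2\zeta(y)$.

We claim that $\zeta(y)=0$ only for $y=0$. If $\zeta(y)=0$, the points $e+\rho^jy$ lie in $\Sigma_0$ and tend to $e$. So they eventually lie in the orbit of $e$. By (N1) and transversality, this orbit meets $e+S$ near $e$ only in $e$. This proves the claim.

**Step 3: central translations.** For small $y\in S$ and $c\in\mathfrak z$, the inverse function theorem gives
$$e+y+c=\operatorname{Ad}(g(y,c))\,(e+\tau_cy).$$
Here $g(y,c)\in\Gamma$ and $\tau_cy\in S$ are analytic in $(y,c)$, and $\tau_0=\mathrm{id}$.

After shrinking $L$, there is a ball $\mathfrak z_0\subset\mathfrak z$ such that each $\tau_c$ with $c\in\mathfrak z_0$ is an isometry of $L$ onto itself. By (2) and Lemma 6(b), $\theta\circ\tau_c=\theta$. Also, $\tau_c$ preserves $\Sigma'\cap L$, and $\zeta(\tau_cy)=\zeta(y)+c$.

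Choose a ball $\Omega\subset L$ with $\zeta(\Sigma'\cap\Omega)\subset\mathfrak z_0$. On the compact set $\Sigma'\cap(\rho^{-1}\Omega\setminus\Omega)$, the function $|\zeta|$ exceeds some $r>0$. Every point of $\Sigma'\setminus\Omega$ is carried into this set by a nonnegative power of $\rho$. So $|\zeta|>r$ on $\Sigma'\setminus\Omega$. Rescaling gives
$$y\in\Sigma',\quad|\zeta(y)|\le r|s|^{2k}\quad\Longrightarrow\quad y\in\rho^k\Omega.$$

Cover $\mathfrak z_0$ by $N_k=O(|s|^{-2k\dim\mathfrak z})$ balls of radius $r|s|^{2k}$, with centres $c_i\in\mathfrak z_0$. Then
$$\Sigma'\cap\Omega\subset\bigcup_{i=1}^{N_k}\tau_{-c_i}^{-1}(\rho^k\Omega).\tag{12}$$
By (3), $d-2\dim\mathfrak z-\alpha\dim\mathcal O>0$. We can therefore fix $k$ with
$$N_k\,|s|^{k(d-\alpha\dim\mathcal O)}\le\tfrac12.\tag{13}$$
Let $\Omega_0$ be the complement in $\Omega$ of the union in (12). It is compact, open and disjoint from $\Sigma'$. So $\theta\in L^\alpha(\Omega_0)$.

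**Step 4: the estimate.** Let $\theta_j$ be the step function obtained by averaging $\theta$ over cosets of the ball of radius $q^{-j}$. Take $j$ so large that $\Omega$, $\rho^k\Omega$ and $\Omega_0$ are unions of such cosets. The isometries $\tau_c$ preserve $\theta_j$.

The preimage under $\rho^k$ of such a coset is a union of such cosets. So (11) and Jensen's inequality give
$$\int_{\rho^k\Omega}|\theta_j|^\alpha\le|s|^{k(d-\alpha\dim\mathcal O)}\int_\Omega|\theta_j|^\alpha.$$
By (13) and the definition of $\Omega_0$,
$$\int_\Omega|\theta_j|^\alpha\le\int_{\Omega_0}|\theta|^\alpha+\frac12\int_\Omega|\theta_j|^\alpha.$$

All terms are finite, so the $\theta_j$ are bounded in $L^\alpha(\Omega)$. They converge to $\theta$ as generalized functions. Since $\alpha>1$, weak compactness gives $\theta\in L^\alpha(\Omega)$. By Lemma 6(a), this contradicts $e\in\Sigma$. ∎

## 7. Proofs of the main theorems

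*Proof of Theorem 1.* We may assume $\alpha>1$. The set of points near which $\Theta_\pi$ is not $L^\alpha$ is closed and $\Gamma$-invariant. If it is nonempty, it contains a reduced element $\gamma$, by Lemma 3.

By Lemma 5 and Propositions 8 and 9, the restriction $\theta$ of $\Theta_\pi$ to the slice at $\gamma$ equals $\sum c_{\mathcal O}\widehat\mu_{\mathcal O}$ near $0\in\mathfrak h$. Proposition 10, applied to $B$, shows that $\theta$ is $L^\alpha$ near $0$. By Lemma 6(a), $\Theta_\pi$ is $L^\alpha$ near $\gamma$, a contradiction. ∎

*Proof of Theorem 2.* Choose a linear complement $\mathfrak m$ to $\mathfrak h$ in $\mathfrak g$. The map
$$\Psi_0(m,y)=\operatorname{cay}(m)\,z(y)\operatorname{cay}(m)^{-1}$$
has a bijective strict derivative at $0\in\mathfrak m\times\mathfrak h$. By Lemma 4, it maps a product of small balls homeomorphically onto a neighbourhood of $\gamma$, and takes Haar measure to a Haar measure. Let $\Upsilon$ be the second component of its inverse.

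Let $\nu$ be a smooth measure on this product. Averaging $(\Psi_0)_*\nu$ over conjugation by a compact open subgroup of $\Gamma$ does not change its pairing with $\Theta_\pi$. The average is $\Psi_*\nu'$, where $\nu'$ is a smooth compactly supported measure on $\Gamma\times L$ with the same $y$-marginal as $\nu$. Hence $\Psi_0^*\Theta_\pi=1\otimes\theta$. The expansion now follows from Propositions 9 and 10. ∎

Both proofs use only that $\Theta_\pi$ is admissible in the sense of §3. So both conclusions hold for every invariant generalized function on $G$ or $\mathfrak g$ with nilpotent wave front.

**Special linear and special unitary groups.** Let $A$ be $*$-simple, with an involution of the second kind and degree prime to $p$. Let $G'\subset G$ be the kernel of the reduced norm. Then $\Gamma=(Z\cap G)G'$ is open of finite index, and multiplication $(Z\cap G)\times G'\to\Gamma$ is a local isomorphism. An irreducible representation of $G'$ extends to $\Gamma$, with $Z\cap G$ acting by a smooth character. So its character lies in $L^\alpha_{\rm loc}(G')$ for $1\le\alpha<1+2/n$.

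**Sharpness.** Let $G=GL_n(F)$ with $n\ge2$, and let $\pi$ be the representation on locally constant functions on the flag variety. Consider elements near $1$ with distinct eigenvalues $x_i\in F$, and put $\Delta=\prod_{i<j}(x_i-x_j)$. On these elements $\Theta_\pi=n!\,|\Delta|^{-1}$. The orbital integral of the indicator function of a principal congruence subgroup is a positive multiple of $|\Delta|^{-1}$.

By Weyl's integration formula, these elements contribute a positive multiple of $\int|\Delta|^{1-\alpha}\,dx$ to the integral of $|\Theta_\pi|^\alpha$ over that subgroup. The polynomial $\Delta$ is homogeneous of degree $n(n-1)/2$ in $n-1$ differences. So this integral diverges at $\alpha=1+2/n$.
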